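\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{examp}{Example}

\newcommand\fg{\mathfrak{g}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\DD{{\mathbb D}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Res{\operatorname{Res}}
\newcommand\la{\lambda}
\newcommand\tP{\widetilde P}

\begin{document}
\title[Integrable rank 2 SR-structures]{Integrable homogeneous\\ rank 2 sub-Riemannian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the integrable left-invariant rank 2 sub-Riemannian structures on all Lie groups: either the Lie algebra has an abelian ideal of codimension one, or the null directions of the metric satisfy the Dolan--Grady relations. In these cases integrals of degree at most 2 suffice. In all other cases there is no complete family of meromorphic integrals, even locally. The classification extends to homogeneous spaces. In particular, the structures of dimension 6, 7 and 8 studied by Kruglikov, Vollmer and Lukes-Gerakopoulos have no final integral of any degree.
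\end{abstract}
\maketitle

\section*{Introduction}

A sub-Riemannian (SR) manifold is a connected manifold $M^n$ with a bracket-generating distribution $\Delta$ and a Euclidean metric $g$ on $\Delta$. If $\Delta$ has rank 2 and $e_1,e_2$ is an orthonormal frame, the normal geodesics are governed by the Hamiltonian $H=\frac12(e_1^2+e_2^2)$ on $T^*M$. The structure is {\em Liouville integrable} if $H$ belongs to a set of $n$ commuting functions that are independent almost everywhere.

Homogeneity does not guarantee integrability, as Montgomery, Shapiro and Stolin \cite{MSS} showed on a Carnot group of rank 3. For rank 2, Kruglikov, Vollmer and Lukes-Gerakopoulos \cite{KVL} considered three Carnot groups, of dimensions 6, 7 and 8, on which the Hamiltonian and the commuting Noether integrals fall one short of the required number. They proved by computer that this {\em final integral} cannot be a polynomial in momenta of degree $\le6$, $\le6$ and $\le5$ respectively. Numerical evidence of chaos appears in \cite{Sa,KVL,BBKM}. Lokutsievskii and Sachkov \cite{LS} then proved non-integrability, by splitting of separatrices, for free Carnot groups of step $\ge4$; this includes the 8-dimensional example.

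On the positive side, integrability is known for all 3-dimensional groups and several Carnot groups of dimension $\le8$ (see \cite{KVL}), for two families of Engel structures \cite{BM}, and for nilpotent groups with an abelian normal subgroup of codimension one \cite{BLP}.

In this paper we settle the question for every left-invariant rank 2 structure on every Lie group, nilpotent or not. Put $a=e_1+ie_2$, $b=e_1-ie_2$. {\em The structure is integrable if and only if the Lie algebra has an abelian ideal of codimension one, or}
\begin{equation}\label{DG}
[a,[a,[a,b]]]=\kappa\,[a,b]\quad\text{\em for some }\kappa\in\C .
\end{equation}
Here it makes no difference whether one asks for global commuting integrals of degree $\le2$, for polynomial integrals of any degree, or only for a complete, possibly non-commutative, family of meromorphic germs at a point of the zero section. The precise statement is Theorem~\ref{Tmain}. Equation \eqref{DG} and its conjugate are the Dolan--Grady relations \cite{DG}, which for $\kappa\neq0$ define the Onsager algebra. One consequence is that groups such as $SU(3)$, $SO(5)$ or $SL(3,\R)$ carry no integrable left-invariant structure of rank 2.

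In Section~\ref{S2} we construct the integrals, and in Section~\ref{S3} we derive an obstruction that needs no symmetry. It shows that no analytic metric at all is integrable on the three distributions of \cite{KVL} (Theorem~\ref{Tgen}). Section~\ref{S4} contains the classification on Lie groups, and Section~\ref{S5} extends it to the remaining homogeneous spaces. In Section~\ref{S6} we remove the degree bounds from the theorems of \cite{KVL}.

The obstruction is a residue along complex geodesics of zero energy. It belongs to the circle of ideas of Ziglin \cite{Z} and Morales-Ruiz, Ramis and Sim\'o \cite{MRS}, but we prove it directly, and no computer is used. The method says nothing about merely smooth integrals or about real chaotic dynamics, so it does not replace the dynamical information in \cite{LS}.

%%%%%%%%%%%%%%%%%
\section{Complete families of integrals and null frames}\label{S1}

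Throughout, SR-structures are real-analytic and of rank 2. Vector fields are identified with fiber-linear functions on $T^*M$, so that $\{x,y\}=[x,y]$. We write $\Delta_k$ for the span of brackets of length $\le k$, and also for its complexification.

\subsection{\sl Integrability.}\label{S1.1}
Functionally independent integrals $F_1,\dots,F_m$ form a {\em complete family} if at generic points their differentials span a coisotropic subspace. Equivalently, the matrix $\{F_i,F_j\}$ has generic rank $2(m-n)$. For $m=n$ this is Liouville integrability; $m>n$ covers non-commutative integrability. We call the structure {\em integrable at} $q\in M$ if it has a complete family of meromorphic germs (quotients of convergent real power series) at the zero covector over $q$.

This includes the usual notions. Suppose that over a connected open set there is a complete family of smooth integrals $F_i$ that are polynomial in momenta, or are power series in momenta converging in $C^1$ near the zero section. Their homogeneous components are integrals, and are analytic by Appendix~\ref{A}. Take a maximal independent set of these components. At generic points near the zero section its differentials span a space containing all $dF_i$, which is therefore coisotropic. So the structure is integrable at each point of the open set.

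\subsection{\sl Null frames.}
With $a,b$ as above we have $2H=ab$. Put
$$
c=[a,b],\qquad y_k=\ad_a^k b,\qquad\text{so that }\ y_0=b,\quad y_1=c,\quad \bar c=-c .
$$
Then $\Delta_2=\langle a,b,c\rangle$ and $\Delta_3=\Delta_2+\langle[a,c],[b,c]\rangle$. A rotation of the frame multiplies $a$ by $e^{i\theta}$ and $\kappa$ in \eqref{DG} by $e^{2i\theta}$.

\subsection{\sl Lie groups.}
For a connected Lie group $G$ and $\xi\in\fg^*$ let $\omega_\xi(x,y)=\langle\xi,[x,y]\rangle$. A polynomial on $\fg^*$ has a left-invariant and a right-invariant extension to $T^*G$. The following fact is standard.

\begin{lemma}\label{LR}
Suppose that some polynomials on $\fg^*$ Poisson-commute and that their differentials at $\xi$ span a maximal $\omega_\xi$-isotropic subspace. Then all their left- and right-invariant extensions commute, and the differentials of these span a Lagrangian subspace at $\xi\in T_e^*G$.
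\end{lemma}

\begin{proof}
Let $k=\dim\ker\omega_\xi$. The differentials of all left-invariant and of all right-invariant functions fill two subspaces that are skew-orthogonal complements of each other, and so meet in dimension $k$. Our functions span $(\dim G+k)/2$ dimensions in each, hence at least $\dim G$ in total.
\end{proof}

%%%%%%%%%%%%%%%%%
\section{Two integrable families on Lie groups}\label{S2}

\subsection{\sl An abelian ideal of codimension one.}\label{S2.1}
If $\fg$ has such an ideal, a basis of it gives $n-1$ commuting right-invariant linear integrals. They are independent of $H$, because the ideal does not contain $\Delta$. So the structure is Liouville integrable.

\subsection{\sl The Dolan--Grady relations.}\label{S2.2}
Assume \eqref{DG}, and rotate the frame to make $\kappa$ real. Let $\cO_\kappa=\R[\la]^3$, with standard basis $e_1,e_2,e_3$ and bracket
$$
[x,y]=A(x\times y),\qquad A=\operatorname{diag}(\la+\kappa,\la,1).
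$$
This is a Lie algebra over $\R$, and $e_1,e_2$ satisfy \eqref{DG}. For $\kappa\ne0$ it is a real form of the Onsager algebra, whose presentation by \eqref{DG} is known; see \cite{DR}. We include an argument for all $\kappa$.

\begin{lemma}\label{pres}
A real Lie algebra generated by $e_1,e_2$ satisfying \eqref{DG} is a quotient of $\cO_\kappa$.
\end{lemma}

\begin{proof}
Filter the universal such algebra by length of brackets. In the complexified associated graded algebra, $\ad_a^3b=\ad_b^3a=0$. By the Gabber--Kac theorem these relations define the positive part of the affine algebra $A_1^{(1)}$, whose graded components have dimensions $2,1,2,1,\dots$ \cite[Theorems 9.11 and 7.4]{Kac}. In $\cO_\kappa$, brackets of length $2j+1$ add the vectors $\la^je_1,\la^je_2$, and brackets of length $2j+2$ add $\la^je_3$. So the universal algebra maps onto $\cO_\kappa$, bijectively on each term of the filtration.
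\end{proof}

The integrals below come from the usual loop algebra construction \cite{RS}; compare \cite{BBC} for the Onsager algebra. The point to be proved is their completeness on every finite-dimensional quotient.

\begin{theorem}\label{Tint}
A left-invariant SR-structure satisfying \eqref{DG} is Liouville integrable, with integrals of degree at most $2$ in momenta.
\end{theorem}

\begin{proof}
Write $\fg=\cO_\kappa/I$. For a Laurent series in $\la^{-1}$ let $(\cdot)_+$ be the polynomial part, $(\cdot)_-$ the remainder, and $\Res$ the coefficient of $\la^{-1}$. The pairing $\langle\xi,x\rangle=\Res\,\xi\cdot x$ identifies $\fg^*$ with a space of vector series $\xi=O(\la^{-1})$. Put
$$
\nu=\nu_\xi=A\xi=\nu_0+O(\la^{-1}),\qquad \nu_0=(\xi(e_1),\xi(e_2),0),
$$
and define quadratic forms on $\fg^*$ by $\xi\cdot A\xi=\sum_{k\ge0}Q_k\la^{-k-1}$. Then $Q_0=2H$ and
$$
dQ_k=2(\la^k\nu)_+,\qquad \omega_\xi(x,y)=\Res\det(\nu,x,y),\qquad \xi\circ\ad_x=(\nu\times x)_- .
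$$
For polynomials $f,h$ we have
$$
\det(\nu,(f\nu)_+,(h\nu)_+)=\det(\nu,(f\nu)_-,(h\nu)_-)=O(\la^{-2}),
$$
so the $Q_k$ commute. By Lemma~\ref{LR} it remains to show that for generic $\xi$ the $dQ_k$ and the center of $\fg$ span a maximal isotropic subspace.

{\em Denominators.} The ideal $I$ has finite codimension, so it contains $f_1e_1$ and $f_2e_2$ for some nonzero polynomials $f_i$. The products $\nu_\xi\times f_ie_i$ are polynomial. Hence all $\nu_\xi$, $\xi\in\fg^*$, are rational and have a least common denominator $D(\la)$. The image of $D\cO_\kappa$ in $\fg$ is central, since $(\nu_\xi\times Dx)_-=0$ for all $\xi$.

{\em For generic $\xi$ the polynomial vector $N=D\nu_\xi$ has no complex zeros.} For $\la_0\in\C$ consider the subspace $L(\la_0)\subset\fg_\C^*$ on which $N(\la_0)=0$. It is proper if $D(\la_0)=0$, by minimality of $D$. Let $D(\la_0)\ne0$. If $\nu_0$ vanishes on $L(\la_0)$, the codimension is at least 2. Otherwise take $\xi\in L(\la_0)$ with $\nu_0\neq0$. For constant $x\in\C^3$ the covector $\xi'=\xi\circ\ad_x=(\nu-\nu_0)\times x$ satisfies
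$$
\nu_{\xi'}(\la_0)=-A(\la_0)(\nu_0\times x).
$$
The vectors $\nu_0\times x$ fill a plane containing $e_3$. So $L(\la_0)$ is proper, and has codimension at least 2 if $\det A(\la_0)\ne0$. Thus all but finitely many $L(\la_0)$ have codimension at least 2, and the union of all of them lies in a proper algebraic subset.

{\em Maximality.} Take a real $\xi$ outside this subset, with $\nu_0\ne0$. Let $x\in\cO_\kappa$ be $\omega_\xi$-orthogonal to all $dQ_k$, and put $r=(\nu\times x)_+$, $s=(\nu\times x)_-$. For every polynomial $f$,
$$
0=\Res\, s\cdot(f\nu)_+=\Res f\,(s\cdot\nu).
$$
So $s\cdot\nu=0$, and hence $r\cdot N=0$. Choose a polynomial vector $\ell$ with $\ell\cdot N=1$. Then $r=N\times(r\times\ell)=\nu\times x'$, where $x'=D\,(r\times\ell)$ is central in $\fg$. Now $\nu\times(x-x')=s=O(\la^{-1})$, and $\nu\cdot\nu$ has nonzero constant term. Therefore $x-x'=f\nu+O(\la^{-1})$ for a Laurent series $f$. This gives $x-x'=(f_+\nu)_+$, a linear combination of the $dQ_k$.
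\end{proof}

%%%%%%%%%%%%%%%%%
\section{Method to obstruct integrability}\label{S3}

No symmetry is assumed in this section. Let the structure be integrable at $q$, and complexify a neighborhood of $q$.

\subsection{\sl Residues along null geodesics.}
Let $\Phi_w$ be the Hamiltonian flow of $a$, so that $\partial_w(f\circ\Phi_w)=\{a,f\}\circ\Phi_w$. It is fiberwise linear and preserves the hypersurface $\Sigma=\{a=0\}$. The vector field
$$
Y(w)=b\circ\Phi_w=\sum_{k\ge0}y_k\frac{w^k}{k!}
$$
is holomorphic in $w$ in a small disc $\DD$ centered at $0$. For $\xi\in\Sigma$ put
$$
P_\xi(w)=\langle\xi,Y(w)\rangle,\qquad B_\xi(w,w')=\langle\xi,[Y(w),Y(w')]\rangle .
$$

\begin{prop}\label{double}
If $\DD$ is small enough, then for every $\xi\in\Sigma$ over $q$ and any two circles $\Gamma_1,\Gamma_2\subset\DD$ free of zeros of $P_\xi$,
\begin{equation}\label{dres}
\oint_{\Gamma_1}\oint_{\Gamma_2}\frac{B_\xi(w,w')}{P_\xi(w)^2P_\xi(w')^2}\,dw'\,dw=0 .
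\end{equation}
\end{prop}

\begin{proof}
The identity is homogeneous in $\xi$. So we may assume that all points $\Phi_w(\xi)$, $w\in\DD$, lie in a small connected neighborhood of the zero covector where a complete family $F_1,\dots,F_m$ is meromorphic. By continuity it suffices to prove \eqref{dres} at points of $\Sigma$ arbitrarily close to $\xi$. We are thus free to move $\xi$ slightly within $\Sigma$, finitely many times.

The span of the $dF_i$ is coisotropic and skew-orthogonal to $dH$, so it contains $dH$. We may therefore take $F_1=H$. After multiplying $F_2,\dots,F_m$ by powers of $H$, we may assume that they are holomorphic at generic points of $\Sigma$. Move $\xi$ to such a point with $b(\xi)\neq0$. For $w$ outside a discrete set, all $F_i$ are holomorphic and $b\ne0$ at $\Phi_w(\xi)$. Deform the $\Gamma_j$ slightly to avoid this set, and join them to $0$ by arcs avoiding it. We obtain a connected compact set $C\subset\DD$, and we work near $\{\Phi_w(\xi):w\in C\}$. There every holomorphic integral $f$ satisfies
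\begin{equation}\label{af}
\{a,f\}=-a\,\{b,f\}/b ,
\end{equation}
so $f|_\Sigma$ is constant along the orbits of $\Phi$.

Next we arrange that the $dF_i$ are independent at $\xi$, by the device of Ziglin's lemma \cite{Z}. Suppose that $dF_1\wedge\dots\wedge dF_m$ vanishes on $\Sigma$. Then the restrictions of $F_2,\dots,F_m$ to $\Sigma$ are dependent. After moving $\xi$ and renumbering, $F_m=\Psi(F_2,\dots,F_{m-1})$ on $\Sigma$ near $\xi$, with $\Psi$ holomorphic. By invariance this relation holds on $\Sigma$ near all the points $\Phi_w(\xi)$, $w\in C$. So we can replace $F_m$ by the holomorphic integral $(F_m-\Psi)/H$. This keeps the span of the differentials off $\Sigma$, and lowers the order of vanishing of the wedge product along $\Sigma$ by one. After finitely many steps and a last move of $\xi$, the $dF_i$ are independent at $\xi$. By continuity they span a coisotropic subspace $E$ there.

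Let $f$ be one of the $F_i$. For $w$ near $C$ write $f\circ\Phi_w=f+a\,h$, where $h$ is holomorphic near $\{\xi\}\times C$. By \eqref{af},
$$
\partial_wh=-\{Y(w),f+ah\}/Y(w).
$$
Evaluate at $\xi$, using $a(\xi)=0$ and $\{a,Y(w)\}=Y'(w)$:
$$
\partial_w\Bigl(\frac{h}{P_\xi(w)}\Bigr)=-\frac{\{Y(w),f\}(\xi)}{P_\xi(w)^2}.
$$
Hence the vector fields $R_j=\oint_{\Gamma_j}Y(w)P_\xi(w)^{-2}dw$, with $\xi$ frozen, satisfy $\{R_j,f\}(\xi)=0$. So $dR_1$ and $dR_2$ lie in the isotropic space $E^\perp$, and $\{R_1,R_2\}(\xi)=0$. This is \eqref{dres}.
\end{proof}

\subsection{\sl Covectors annihilating $\Delta_2$.}
Assume that $\dim\Delta_2=3<\dim\Delta_3$ at $q$. By conjugation symmetry, $y_2\notin\Delta_2$. For $\xi\in\Delta_2^\perp$ the function $P_\xi$ vanishes at $0$ to order at least 2. Put
$$
\tP_\xi(w)=B_\xi(0,w)=\langle\xi,[b,Y(w)]\rangle .
$$

\begin{lemma}\label{nores}
If $\xi\in\Delta_2^\perp$ and $P_\xi\not\equiv0$, then $\tP_\xi/P_\xi^2$ has no residues in $\DD$. In particular, with $p_k=\xi(y_k)$ and $B_k=\xi([b,y_k])$, we have on $\Delta_2^\perp$
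\begin{equation}\label{cubic}
p_2^2B_3-2p_2p_3B_2+(2p_3^2-p_2p_4)B_1=0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a circle $\Gamma$ free of zeros of $P_\xi$. Approximate $\xi$ by $\eta\in\Delta^\perp$ with $\eta(c)\ne0$, so that $0$ is a simple zero of $P_\eta$. At any simple zero of $P$,
\begin{equation}\label{simple}
\Res\,\frac{f}{P^2}=\frac{f'P'-fP''}{P'^3}.
\end{equation}
Apply \eqref{dres} to $\eta$, with $\Gamma_1$ a tiny circle around $0$ and $\Gamma_2=\Gamma$:
$$
\oint_\Gamma\frac{\eta(y_1)\,\partial_wB_\eta(0,w')-\eta(y_2)B_\eta(0,w')}{P_\eta(w')^2}\,dw'=0 .
$$
As $\eta\to\xi$ this becomes $p_2\oint_\Gamma\tP_\xi P_\xi^{-2}dw'=0$. Since $p_2\not\equiv0$ on $\Delta_2^\perp$, the integral vanishes by continuity. For $p_2\ne0$, the residue at $0$ is the left side of \eqref{cubic} times $2/(3p_2^4)$.
\end{proof}

\subsection{\sl An obstruction for arbitrary metrics.}

\begin{theorem}\label{Tgen}
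Let an analytic rank 2 SR-structure be integrable at a point $q$ where $\dim\Delta_3=5$. Then at $q$
$$
[a,[a,[a,b]]]\in\bigl\langle a,\ b,\ [a,b],\ [a,[a,b]]\bigr\rangle .
$$
Consequently $\dim\Delta_4\le6$. If $\dim\Delta_4=6$, then the quadratic form $x\mapsto[x,[x,[e_1,e_2]]]\bmod\Delta_3$ on $\Delta_q$ is a nonzero multiple of $g$.
\end{theorem}

\begin{proof}
By \eqref{cubic}, $p_2$ divides $p_3^2B_1$ in the polynomial ring of $\Delta_2^\perp$. The linear forms $p_2$ and $B_1$ are independent, because $\dim\Delta_3=5$. So $p_2$ divides $p_3$, which is the first claim. By conjugation, both $[a,[a,c]]$ and $[b,[b,c]]$ lie in $\Delta_3$. Hence $\Delta_4/\Delta_3$ is spanned by $[a,[b,c]]=[b,[a,c]]$, and the quadratic form vanishes on the null vectors $a,b$ of $g$.
\end{proof}

Thus no analytic metric is integrable on a distribution whose growth vector begins with $(2,3,5,7)$ or $(2,3,5,8)$. The same holds for $(2,3,5,6)$ when the above form is degenerate or indefinite, that is, in the parabolic and hyperbolic cases of \cite{KVL}.

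%%%%%%%%%%%%%%%%%
\section{Left-invariant SR-structures in all dimensions}\label{S4}

\begin{theorem}\label{Tmain}
For a left-invariant rank 2 SR-structure on a connected Lie group $G$ the following are equivalent:
\begin{itemize}
\item[(i)] it is integrable at some point, in the sense of \S\ref{S1.1};
\item[(ii)] it is Liouville integrable on $T^*G$, with integrals of degree at most $2$ in momenta;
\item[(iii)] $\fg$ has an abelian ideal of codimension one, or \eqref{DG} holds.
\end{itemize}
\end{theorem}

Section~\ref{S2} gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is clear. We now assume (i) and prove (iii). All vector fields are left-invariant, and $Y(w)=e^{w\ad_a}b$.

\subsection{\sl Dimension at most 4.}\label{S4.1}
For $n=2$ there is a one-dimensional ideal. Let $n=3$. If $\fg$ is unimodular, then $[\Delta,c]\subset\Delta$ and \eqref{DG} holds. Otherwise the kernel of $\operatorname{tr}\ad$ is a unimodular ideal of dimension 2, hence abelian.

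From now on $n\ge4$, so $\dim\Delta_3\in\{4,5\}$ and Lemma~\ref{nores} applies. If $\dim\Delta_3=4$, there is a real orthonormal basis $X,u$ of $\Delta$ such that $[u,v]\in\Delta_2$, where $v=[X,u]$. The line $\R u$ is unique.

\begin{lemma}\label{eps}
If $\dim\Delta_3=4$, then $[u,v]\in\Delta$, and $[u,y_2]\in\Delta_2$.
\end{lemma}

\begin{proof}
Take $a=X+iu$, so that $y_1=-2iv$. Write $[u,v]\equiv\varepsilon v\bmod\Delta$, with $\varepsilon$ real. The remaining congruences are modulo $\Delta_2$, which is $\ad_u$-invariant. The Jacobi identity gives
$$
[u,y_2]=[a,[u,y_1]]\equiv\varepsilon y_2,\qquad [u,[X,v]]=[X,[u,v]]\equiv\varepsilon[X,v].
$$
We have $2i\langle\xi,[u,Y(w)]\rangle=P_\xi'-\tP_\xi$, and $P'_\xi/P_\xi^2$ has no residues. So \eqref{cubic} also holds with $\xi([u,y_k])$ in place of $B_k$. It then says that $[u,y_3]\equiv2\varepsilon y_3$, that is,
$$
[u,\ad_a^2v]\equiv2\varepsilon\ad_a^2v .
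$$
The imaginary part of $\ad_a^2v$ is $2[X,[u,v]]\equiv2\varepsilon[X,v]$. Taking imaginary parts we get $2\varepsilon^2[X,v]\equiv4\varepsilon^2[X,v]$. Since $[X,v]\notin\Delta_2$, it follows that $\varepsilon=0$.
\end{proof}

Let $n=4$, and write $[u,v]=\sigma u+\tau X$. The vector $z=[X,v]+\sigma X$ commutes with $u$ and completes $X,u,v$ to a basis. Subtracting a multiple of $u$ from $z$, we obtain
$$
[X,v]=z-\sigma X+\rho u,\qquad [z,u]=0,\qquad [z,X]=sX+tu+kz ,
$$
and hence $[z,v]=sv$. Applying the derivation $\ad_z$ to the formulas for $[u,v]$ and $[X,v]$ gives $\tau k=0$ and
$$
2s(z-\sigma X+\rho u)+t(\sigma u+\tau X)+ksv=-\sigma(sX+tu+kz).
$$
Thus $ks=0$ and $2s=-\sigma k$, so $s=0$. Then $\sigma k=\tau k=\sigma t=\tau t=0$. If $\sigma=\tau=0$, then $\langle u,v,z\rangle$ is an abelian ideal. Otherwise $z$ is central and $[\Delta,v]\subset\Delta+\R z$, which implies \eqref{DG}.

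\smallskip
For $n\ge5$ we distinguish cases by means of the $\ad_a$-invariant space
$$
W=\langle a,y_0,y_1,y_2,\dots\rangle\subset\fg_\C,\qquad d=\dim W-1\ge3 .
$$
It has the basis $a,y_0,\dots,y_{d-1}$. The space $\cP=\{P_\xi:\xi(a)=0\}$ is dual to $W/\C a$. The orders of vanishing at $0$ of its nonzero elements are exactly $0,\dots,d-1$.

\subsection{\sl The case $d\ge4$: an abelian ideal.}
Let $\cP_2\subset\cP$ consist of the functions of order $\ge2$. Choose $P_1=w^2+\dots$ and $P_2=w^3+\dots$ in $\cP_2$. Their Wronskian is $\mathcal W=P_1P_2'-P_2P_1'=w^4+\dots$. For small $t\neq0$, Lemma~\ref{nores}, formula \eqref{simple} and continuity give
\begin{equation}\label{hyp}
\tP_\xi'(t)P_\xi'(t)=\tP_\xi(t)P_\xi''(t)\qquad\text{whenever }\ \xi\in\Delta_2^\perp,\ \ P_\xi(t)=0 .
\end{equation}

{\em Step 1: $W=\fg_\C$.} Let $\eta\in W^\perp$, and choose $\xi$ with $P_\xi=P_1(t)P_2-P_2(t)P_1$. Subtracting the identities \eqref{hyp} for $\xi+\eta$ and for $\xi$, we get $\tP_\eta'\mathcal W=\tP_\eta\mathcal W'$ at $t$. So $\tP_\eta$ is a constant multiple of $\mathcal W$. As $\eta$ is arbitrary, $[y_0,y_k]\in W$ for $k\le3$. Applying $\ad_a$ to $[y_0,y_2]$, $[y_1,y_2]$, $[y_0,y_3]$ in turn, we find that $[y_1,y_2]$, $[y_1,y_3]$, $[y_0,y_4]$ lie in $W$. So the constant is zero and $[b,W]\subset W$. Since $a,b$ generate $\fg_\C$, the claim follows.

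\smallskip
Now $\xi\in\Delta_2^\perp$ is determined by $P=P_\xi\in\cP_2$, and we write $\tP=\tP_\xi$. Note that $\tP(0)=0$, and that $\tP=P_{\xi\circ\ad_b}\in\cP$.

{\em Step 2: there is a holomorphic germ $\varphi$ at $0$ such that $\tP=\varphi P'-\varphi'P$ for all $P\in\cP_2$.} Define meromorphic germs $\varphi,\psi$ by requiring
\begin{equation}\label{phipsi}
\tP=\varphi P'+\psi P
\end{equation}
for $P=P_1,P_2$. If $d=4$, these span $\cP_2$. If $d\ge5$, then $P(t),P'(t),P''(t)$ are independent linear forms on $\cP_2$ for small $t\ne0$. By \eqref{hyp}, $P'(t)$ then divides $\tP(t)$ on the hyperplane $P(t)=0$, so $\tP(t)$ is a linear combination of $P'(t)$ and $P(t)$. In both cases \eqref{phipsi} holds on all of $\cP_2$. Substituting it into \eqref{hyp} gives $\psi=-\varphi'$.

If $\varphi$ has order $k$ and $P$ has order $l\ne k$, then
\begin{equation}\label{ord}
\operatorname{ord}(\varphi P'-\varphi'P)=k+l-1 .
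\end{equation}
Taking $l=2$ and using $\tP(0)=0$, we see that $\varphi$ has no pole.

\smallskip
{\em Step 3: $\varphi$ is constant.} From $\tP'(0)=\varphi(0)P''(0)$ we get $[b-\varphi(0)a,c]\in\Delta_2$. Thus $\dim\Delta_3=4$, and $b-\varphi(0)a$ is a nonzero multiple of $u$. With $\varphi_1=\varphi-\varphi(0)$,
\begin{equation}\label{uY}
\varphi_1P'-\varphi_1'P=\langle\xi,[b-\varphi(0)a,Y(w)]\rangle\in\cP .
\end{equation}
By Lemma~\ref{eps} the right side is $O(w^3)$. Taking $P=P_1$ shows that $\varphi_1'(0)=0$. Suppose that $\varphi_1\not\equiv0$ has order $k\ge2$. Choose $P$ of order $l=d-1$ if $k\neq d-1$, and of order $l=d-2$ otherwise. By \eqref{ord}, the function \eqref{uY} has finite order at least $d$, which is impossible in $\cP$.

\smallskip
{\em Step 4.} Put $U(w)=e^{w\ad_a}u$. By \eqref{uY} and Step 3,
$$
[U(0),U(w)]\in\Delta_2=\langle a,U(0),U'(0)\rangle .
$$
Replacing $w$ by $-w$ and applying $e^{w\ad_a}$, we see that this bracket also lies in $\langle a,U(w),U'(w)\rangle$. For small $w\neq0$ the two spaces meet in $\C a$, because $\mathcal W(w)\ne0$. Hence $[U(w),U(w')]=\chi(w,w')\,a$ for a function $\chi$. The Jacobi identity becomes
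$$
\chi(w_1,w_2)U'(w_3)+\chi(w_2,w_3)U'(w_1)+\chi(w_3,w_1)U'(w_2)=0 .
$$
The three vectors $U'(w_i)$ are generically independent, as $y_1,y_2,y_3$ are. So $\chi=0$. The span of all $U(w)$ is therefore abelian and $\ad_a$-invariant, and together with $a$ it spans $\fg_\C$. It is an abelian ideal of codimension one. It is real, being the ideal generated by $u$.

\subsection{\sl The case $d=3$: the Dolan--Grady relations.}
If $\dim\Delta_3=4$, then $W=\Delta_3$ is real and $\ad_a$-invariant, so it is a subalgebra and $n=4$. Hence $\dim\Delta_3=5$ and $[b,c]\notin W$. Write
$$
y_3=\alpha y_2+\beta y_1+\gamma y_0+\mu a .
$$
We must show that $\alpha=\gamma=\mu=0$.

\smallskip
{\em Step 1: $\alpha=0$.} On $\Delta_2^\perp$ we have $p_3=\alpha p_2$, $p_4=(\alpha^2+\beta)p_2$ and $B_3=\alpha B_2+\beta B_1$. So \eqref{cubic} reduces to $\alpha(\alpha B_1-B_2)=0$. If $\alpha\ne0$, then $[b,[a,c]]\equiv\alpha[b,c]\bmod\Delta_2$. Conjugation and the identity $[a,[b,c]]=[b,[a,c]]$ give $[b,[a,c]]\equiv\bar\alpha[a,c]$. This contradicts $\dim\Delta_3=5$.

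\smallskip
{\em Step 2: $\gamma=0$.} Suppose that $\gamma\ne0$. The space $\cP$ consists of the solutions of $P'''=\beta P'+\gamma P$, so $P\mapsto P'$ is invertible on it. For $P=P_\xi\ne0$ let
$$
\Pi_P=\{x\in W:\langle\xi,[a,x]\rangle=0\}.
$$
This is the three-dimensional annihilator of $P'$ in $W$, and it contains $a$.

Let $w_1,w_2\in\DD$ be simple zeros of $P$, and put $R_j=\Res_{w_j}Y/P^2\in W$. Then $R_j\in\Pi_P$, since $P'/P^2$ has no residues. Adding an element of $W^\perp$ to $\xi$ does not change $R_j$, so \eqref{dres} implies $[R_1,R_2]\in W$. Modulo $a$, the vector $-R_j$ is the differential at $P$ of the locally defined function $\rho_j=\Res_{w_j}1/P=1/P'(w_j)$ on $\cP$.

For small $t\neq0$ take the solution with $P(0)=P(t)=0$ and $P''(0)=2$, and let $w_1=0$, $w_2=t$. Then $\rho_1/\rho_2\to-1$ as $t\to0$. On the other hand, $(P'^2-2PP''+\beta P^2)'=-2\gamma P^2$, so
$$
P'(t)^2-P'(0)^2=-2\gamma\int_0^tP^2dw=-\frac{\gamma t^5}{15}+\dots\ne0 .
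$$
Thus $\rho_1/\rho_2$ is not constant. Both $\rho_j$ are homogeneous of degree $-1$, so Euler's identity shows that $d\rho_1$ and $d\rho_2$ are independent on a nonempty open subset of $\cP$. There $\Pi_P=\langle a,R_1,R_2\rangle$, and so $[\Pi_P,\Pi_P]\subset W$. This algebraic condition then holds for all $P\ne0$. Choosing $P'$ of order 2 gives $\Pi_P=\Delta_2$, whence $[b,c]\in W$, a contradiction.

\smallskip
{\em Step 3: $\mu=0$.} Suppose that $\mu\neq0$. Since $[a,y_2-\beta y_0]=\mu a$, the operator $\ad_a$ is nilpotent. Its characteristic polynomial on $W/\C a$ is $x^3-\beta x$, so $\beta=0$ and $\ad_a^3b=\mu a$. Then $a$ and $b=\bar a$ lie in the derived algebra. So $\fg_\C$ is perfect and has a simple quotient. The image of $a$ there is nonzero and nilpotent, and by the Jacobson--Morozov theorem it lies in a subalgebra $\mathfrak{sl}_2$. Project the relation $\ad_a^3b=\mu a$ equivariantly onto this subalgebra. Since $\ad_a^3=0$ on it, we get $\mu a=0$, a contradiction. This completes the proof of Theorem~\ref{Tmain}. \qed

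\subsection{\sl Semisimple groups.}

\begin{cor}
If $\fg_\C$ has a simple quotient other than $\mathfrak{sl}_2(\C)$, then no left-invariant rank 2 SR-structure on $G$ is integrable.
\end{cor}

\begin{proof}
Such an algebra is not solvable, so integrability would force \eqref{DG}. In the proof of Theorem~\ref{Tint} we saw that $D\cO_\kappa$ is central in $\fg$, so it vanishes in any simple quotient. Modulo a nilpotent ideal, $(\cO_\kappa/D\cO_\kappa)\otimes\C$ is a direct sum of three-dimensional algebras.
\end{proof}

\begin{examp}
On $SO(3)^k$ write $a=(a_1,\dots,a_k)$ with $a_j\in\C^3$. In the $j$-th factor $\ad_a^2c=-(a_j\cdot a_j)\,c$. So the structure is integrable exactly when all the complex numbers $a_j\cdot a_j$ coincide. For the problem of a sphere rolling on a sphere they are both zero.
\end{examp}

%%%%%%%%%%%%%%%%%
\section{Maximally symmetric SR-structures}\label{S5}

The isometry group of a homogeneous SR-manifold is a Lie group with compact stabilizers \cite{CL}. In rank 2 the Lie algebra of a stabilizer embeds in $\mathfrak{so}(2)$, see \cite{Mo} and \cite[Appendix B]{KVL}. So, up to coverings, the only homogeneous structures not yet treated are those on $M=G/K$, where $K$ is a circle that rotates the plane $\Delta_o$ at the base point. Let $j$ generate the Lie algebra of $K$. Lift an orthonormal basis of $\Delta_o$ to $e_1,e_2\in\fg$ so that $[j,e_1]=e_2$ and $[j,e_2]=-e_1$. We form $a,b,y_k$ in $\fg_\C$.

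\begin{theorem}\label{Thom}
Such a structure on $G/K$ is integrable at a point if and only if $[a,[a,[a,b]]]=0$. In that case it is Liouville integrable, with integrals of degree at most $2$ in momenta.
\end{theorem}

\begin{proof}
Assume integrability. We claim that $y_3\in\langle j,a,y_0,y_1,y_2\rangle$. This is trivial for $n\le3$. For $n\ge4$, the real $K$-module $\Delta_3/\Delta_2$ is a nonzero quotient of the irreducible module $\Delta_o$, so $\dim\Delta_3=5$. The null fields of a local orthonormal frame on $M$ lift to $fa$ and $f^{-1}b$, with $f$ a nonvanishing function on an open subset of $G$. So the claim follows from Theorem~\ref{Tgen}. Now $\ad_jy_3=-2iy_3$, while $j,a,y_0,y_1,y_2$ have eigenvalues $0,\pm i$. Hence $y_3=0$.

Conversely, let $y_3=0$. The ideal $\fg'\subset\fg$ generated by $e_1,e_2$ as a subalgebra is $\cO_0/I$, and $\fg=\fg'+\R j$. The derivation $\ad_j$ is induced by $x\mapsto e_3\times x$, which preserves all $Q_k$.

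Suppose first that $j\notin\fg'$. Consider the left-invariant extensions of the $Q_k$, and the right-invariant extensions of the $Q_k$ and of the center of $\fg'$. They descend to $T^*M$. Near $o$ they are the integrals of Theorem~\ref{Tint} for the group of $\fg'$, which acts locally simply transitively.

Now let $j\in\fg'=\fg$. By averaging, $j$ is the image of $h(\la)e_3$ for a polynomial $h$. Comparing the brackets of $j$ and $he_3$ with $e_1,e_2$ gives $(1-\la h)\cO_0\subset I$. Modulo $1-\la h$ the matrix $A$ is invertible, and the operators $\ad_{fe_i}\ad_{e_k}$, $i\ne k$, are the off-diagonal elementary matrices with arbitrary coefficients. They preserve $I$. Therefore $I=D\cO_0$ for a divisor $D$ of $1-\la h$, say of degree $l$.

Thus $\fg^*$ consists of all $\xi=\eta/D$ with $\eta\in\R[\la]^3$, $\deg\eta<l$, and
$$
\xi(j)=-\eta_3(0)/D(0),\qquad D^2\,\xi\cdot A\xi=\la(\eta_1^2+\eta_2^2)+\eta_3^2 .
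$$
Take $\xi$ with $\xi(j)=0$ and $\eta_1,\eta_2$ coprime of degree $l-1$. Varying $\eta_1,\eta_2$ shows that the coefficients of $\la,\dots,\la^{2l-1}$ in the last polynomial have independent differentials. Together with $j$ they span an isotropic subspace of dimension $2l$. The kernel of $\omega_\xi$ consists of the multiples of $A\eta$ modulo $D$, so it has dimension $l$. Since $\dim\fg=3l$, our subspace is maximal isotropic. Lemma~\ref{LR} gives $\dim G$ commuting functions of degree $\le2$, independent at $\xi$ and including the left-invariant function $j$. The others descend to $n$ independent commuting integrals on $\{j=0\}/K=T^*M$.
\end{proof}

%%%%%%%%%%%%%%%%%
\section{The final integral in dimensions 6, 7 and 8}\label{S6}

On a Carnot group the grading reduces \eqref{DG} to $\ad_a^3b=0$. The algebra $\cO_0$ is one of the slowly growing graded algebras studied in \cite{Mi}. Its truncations of steps 3, 4 and 5 are the Cartan, the elliptic $(2,3,5,6)$ and the $(2,3,5,6,8)$ structures, which were shown to be integrable in \cite{KVL}.

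Let $G$ be a Carnot group with growth vector $(2,3,5,n)$, $n=6,7,8$, and any left-invariant metric on $\Delta$. Exclude only the case where $n=6$ and the quadratic form of Theorem~\ref{Tgen} is a multiple of $g$; this is the elliptic structure just mentioned. The ideal $[\fg,\fg]$ is abelian, and a basis of it gives right-invariant Noether integrals $I_3,\dots,I_n$. The following result contains Theorems 1--3 of \cite{KVL}.

\begin{theorem}
Every smooth integral on $T^*G$ that is polynomial in momenta, of any degree, and commutes with $I_3,\dots,I_n$ is a polynomial in $H,I_3,\dots,I_n$.
\end{theorem}

\begin{proof}
Let $F$ be such an integral; it is analytic by Appendix~\ref{A}. By Theorem~\ref{Tgen} the structure is not integrable, so $dF\wedge dH\wedge dI_3\wedge\dots\wedge dI_n=0$. For $H>0$ the common level sets of $H,I_3,\dots,I_n$ are regular and diffeomorphic to $G\times S^1$, so $F$ is constant on them. In particular, the polynomial $F|_{T_e^*G}$ is invariant under rotations of $(\xi(e_1),\xi(e_2))$. Hence it is a polynomial in $H,I_3,\dots,I_n$. Every level set meets $T_e^*G$, so the same formula holds on all of $T^*G$.
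\end{proof}

\appendix
\section{Analyticity of polynomial integrals}\label{A}

The proof below borrows from \cite{KM} the idea of recovering a polynomial integral from its values along finitely many geodesics.

\begin{lemma}
A smooth local integral $F$ of an analytic SR-structure that is polynomial in momenta is analytic.
\end{lemma}

\begin{proof}
By Agrachev's theorem \cite{Ag}, in a complete smooth SR-manifold the points joined to a given point $q$ by a normal minimizer, whose initial covector is a regular point of $\exp_q$, form a dense set. Completeness can be arranged by changing the metric away from $q$. So there is a nonempty open set of regular covectors at $q$ whose geodesics stay, for time $1$, in the domain of $F$. Choose $\xi_1,\dots,\xi_N$ in this set such that evaluation at them is an isomorphism from the polynomials of degree $\le\deg F$ onto $\R^N$.

For $q'$ near $q$, the implicit function theorem gives covectors $\xi_i(q')\in T^*_{q'}M$, analytic in $q'$, with $\xi_i(q)=\xi_i$ and $\exp_{q'}\xi_i(q')=\exp_q\xi_i=:q_i$. The number $F(\xi_i(q'))$ is the value of the fixed polynomial $F|_{T^*_{q_i}M}$ at the terminal covector, so it is analytic in $q'$. The coefficients of $F$ at $q'$ are found from these $N$ numbers by solving an invertible linear system with analytic entries.
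\end{proof}

\end{document}
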